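\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsfonts,amsthm,amsmath,amssymb}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
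\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Ext}{Ext}

\title{The Dirichlet Problem for Quasi-Einstein Metrics\\ without Symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $M$ be a compact manifold with boundary, of dimension at least three. We look for smooth quasi-Einstein metrics on $M$ that induce a given metric on $\partial M$, with no symmetry, curvature or smallness assumption on that metric. We prove that every boundary metric is attained if $M$ is a cylinder over any closed manifold, any three-manifold, or any parallelisable manifold. More generally, under a mild hypothesis, a quasi-Einstein metric can be approximated in the interior by others that induce any given larger metric on the boundary. Next, we prove this approximation theorem for Einstein metrics, up to a conformal factor that is arbitrarily close to one. In particular, every conformal class on a sphere is induced by a Ricci-flat metric on the ball.
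\end{abstract}

\section{Introduction}

Let $M$ be a compact connected manifold of dimension $n+1\ge 3$ with non-empty boundary $\Sigma$, and fix $m\ge0$ and $\lambda\in\R$. A Riemannian metric $g$ and a function $u$ form a \textit{quasi-Einstein metric} if
\begin{equation}\label{QE}
Ric(g)+Hess(u)-m\,du\otimes du=\lambda g .
\end{equation}
This equation covers Einstein metrics ($u$ constant), gradient Ricci solitons ($m=0$), static vacuum metrics (among the solutions with $m=1$), and the bases of Einstein warped products \cite{KK}. The Dirichlet problem asks for a solution which induces a given metric $\gamma$ on $\Sigma$.

The known existence results for this problem restrict the boundary data. For flat metrics on the three-ball it is Weyl's embedding problem, which Nirenberg \cite{Ni} and Pogorelov solved when $\gamma$ has positive curvature. Buttsworth solved it for Einstein metrics \cite{Bu1} and quasi-Einstein metrics \cite{Bu2} on $G/H\times[0,1]$, where $G/H$ is a monotypic homogeneous space and the data are $G$-invariant. The equations are then ODEs. Without symmetry, Anderson \cite{An} showed that the Dirichlet problem for Einstein metrics is not elliptic, but that prescribing the conformal class and the mean curvature of the boundary is; see also \cite{Wi}. This has led to a deformation theory near a given solution, for Einstein metrics \cite{An,AH2} and for static metrics \cite{AK,AH1}. Arbitrary data have been treated in two related problems. Gursky and Sz\'ekelyhidi \cite{GS} realise any conformal infinity by an Einstein metric on a collar, and Shi, Wang and Wei \cite{SWW} extend any boundary metric to a metric of positive scalar curvature.

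In this paper, we solve the Dirichlet problem for \eqref{QE} with an arbitrary smooth boundary metric. Our solutions are smooth up to the boundary.

Firstly, we show that every $\gamma$ is attained, for all $m$ and $\lambda$, when $M$ is a cylinder $Q\times[0,1]$ over any closed manifold, when $M$ is three-dimensional, and when $M$ is parallelisable. For instance, any two metrics on a closed manifold of dimension at least two are joined by a gradient Ricci soliton, and any metric on $\mathbb{S}^2$ bounds a static vacuum ball. These statements come from an approximation theorem which holds on every $M$: under a mild hypothesis, a solution whose boundary metric is smaller than $\gamma$ is a limit, in the interior, of solutions whose boundary metric equals $\gamma$. In contrast with \cite{Bu2}, we do not prescribe the boundary values of $u$ exactly. For static metrics, this cannot be done in general.

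Next, we prove the approximation theorem for Einstein metrics, with boundary metric $e^{2\omega}\gamma$ for an arbitrarily small function $\omega$. Thus, every conformal class on $\Sigma$ is attained. Garsia \cite{Ga} and R\"uedy \cite{Ru} proved that every Riemann surface embeds conformally in $\R^3$, and our result is a version of their theorem for Einstein manifolds of all dimensions. The conformal factor cannot be removed when $n=2$. We do not know if it can be removed when $n\ge3$.

The proof starts from the theorem of Nash and Kuiper \cite{Na,Ku}. By wrinkling the boundary inside a given solution, we can make it isometric to $\gamma$. The resulting solution is only H\"older continuous at the boundary, with a very small exponent. The main point is that the linearised boundary value problem is still Fredholm at such a rough solution. The implicit function theorem therefore corrects \textit{smooth} approximations of the wrinkled boundary, uniformly and up to a finite-dimensional error. We remove this error by varying the wrinkles and using Brouwer's fixed point theorem, which plays a similar role in \cite{Ga}.

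\section{Preliminaries and Main Results}

\subsection{Relationship between quasi-Einstein and Einstein metrics}
We write $\mathring M$ for the interior of $M$ and $g|_\Sigma$ for the induced metric, and we set $\Delta=\tr\nabla^2$. By the formula for a conformal change, the pair $(e^{2w}g,(n-1)w)$ solves \eqref{QE} if and only if
\[
Ric(g)=\kappa\,dw\otimes dw+(\Delta w+\lambda e^{2w})g,\qquad \kappa=(n-1)\big(1+m(n-1)\big).
\]
The contracted Bianchi identity then gives $d\Delta w=\big(\frac{2\kappa}{n-1}\Delta w-2\lambda e^{2w}\big)dw$. Hence $\Delta w=W(w)$ for some solution $W$ of the linear ODE
\begin{equation}\label{ODE}
W'(w)=\tfrac{2\kappa}{n-1}W(w)-2\lambda e^{2w}
\end{equation}
(cf.\ \cite{KK}). The number $W(0)$ is a free constant. \textit{Static vacuum} metrics are those with $m=1$, $\lambda=0$ and $W=0$; for these, $e^{-u}$ is harmonic. We are led to the system
\begin{equation}\label{SYS}
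Ric(g)=\kappa\,dw\otimes dw+U(w)g,\qquad \Delta w=W(w),
\end{equation}
which we study in two cases:
\begin{itemize}
\item[(Q)] $\kappa$ is as above, $W$ solves \eqref{ODE}, and $U(w)=W(w)+\lambda e^{2w}$;
\item[(E)] $\kappa=0$, $W=0$ and $U=\lambda$.
\end{itemize}
In case (E), $g$ is Einstein and $w$ is an auxiliary harmonic function. In both cases, $(n-1)U'=2\kappa W$. For $s=(g,w)$, we define the boundary operator
\[
\cD(s)=e^{2w}g|_\Sigma .
\]

\subsection{Dirichlet Conditions}
Our first result has no hypothesis on the boundary metric.

\begin{theorem}\label{T1}
Fix $m\ge0$ and $\lambda\in\R$. Suppose that $M$ immerses in $Q\times\R$ for some closed connected $n$-manifold $Q$. This holds if

(i) $M=Q\times[0,1]$, or

(ii) $M$ is three-dimensional, or

(iii) $M$ is parallelisable.

\noindent Then for every smooth metric $\gamma$ on $\Sigma$, there is a smooth solution $(g,u)$ of \eqref{QE} on $M$ with $g|_\Sigma=\gamma$. In case (iii), the solution $W$ of \eqref{ODE} can be prescribed as well.
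\end{theorem}

In particular, every metric on the boundary of a compact orientable three-manifold extends to a static vacuum metric. To treat general $M$, we start from a given solution $(g_0,u_0)$. A \textit{local symmetry} is a Killing field $X$ of $g_0$, defined on some open set, such that $Xu_0=0$.

\begin{hypothesis}\label{H}
At least one of the following holds:

(a) every local symmetry is zero;

(b) $\Sigma$ is connected and $\pi_1(\Sigma)\to\pi_1(M)$ is onto.
\end{hypothesis}
\noindent Condition (b) also appears in the deformation theory of \cite{An}.

\begin{theorem}\label{T2}
Let $(g_0,u_0)$ be a smooth solution of \eqref{QE} on $M$ satisfying Hypothesis \ref{H}, and let $\gamma$ be a smooth metric on $\Sigma$ with $\gamma>g_0|_\Sigma$. Then there are smooth solutions $(g_j,u_j)$ on $M$, with the same $m$, $\lambda$ and $W$, such that
\[
g_j|_\Sigma=\gamma .
\]
They converge to $(g_0,u_0)$ smoothly on compact subsets of $\mathring M$, and $u_j\to u_0$ uniformly on $\Sigma$.
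\end{theorem}

\begin{theorem}\label{T3}
Let $g_0$ be a smooth metric on $M$ with $Ric(g_0)=\lambda g_0$, and suppose that $(g_0,0)$ satisfies Hypothesis \ref{H}. Let $\gamma$ be a smooth metric on $\Sigma$ with $\gamma>g_0|_\Sigma$. Then there are smooth metrics $g_j$ on $M$ such that
\[
Ric(g_j)=\lambda g_j,\qquad g_j|_\Sigma=e^{2\omega_j}\gamma ,
\]
$\omega_j\to0$ uniformly, and $g_j\to g_0$ smoothly on compact subsets of $\mathring M$. In particular, every conformal class on $\Sigma$ is induced by an Einstein metric with constant $\lambda$.
\end{theorem}

\begin{cor}\label{C}
Suppose that $M$ is parallelisable and satisfies (b) of Hypothesis \ref{H}; for example, $M$ can be a ball. For all $\lambda\in\R$ and $\varepsilon>0$, and every smooth metric $\gamma$ on $\Sigma$, there is a smooth metric $g$ on $M$ with $Ric(g)=\lambda g$ and $g|_\Sigma=e^{2\omega}\gamma$, where $|\omega|<\varepsilon$.
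\end{cor}

Theorems \ref{T2} and \ref{T3} are cases (Q) and (E) of the following result. In it, a local symmetry is a Killing field of $g_0$ that annihilates $w_0$.

\begin{theorem}\label{T4}
Let $s_0=(g_0,w_0)$ be a smooth solution of \eqref{SYS} on $M$ satisfying Hypothesis \ref{H}, with $w_0=0$ in case (E). Let $\gamma>\cD(s_0)$ be smooth. Given $\varepsilon>0$, $k\in\mathbb{N}$ and a compact set $K\subset\mathring M$, there is a smooth solution $s=(g,w)$ of \eqref{SYS} on $M$ with
\[
\cD(s)=\gamma,\qquad \|s-s_0\|_{C^k(K)}<\varepsilon,\qquad \sup_\Sigma|w-w_0|<\varepsilon .
\]
\end{theorem}

We prove Theorem \ref{T4} in Sections 3--5. In Section 6, we deduce Theorem \ref{T1} and Corollary \ref{C}, and discuss non-existence and non-uniqueness.

\section{Wrinkling the Boundary}

We need a $C^{1,\beta}$ version of the Nash--Kuiper theorem with a Riemannian target and with continuous dependence on the metric. The proof follows the scheme of Conti, De Lellis and Sz\'ekelyhidi \cite{CDS}, whose target is Euclidean. Since any $\beta>0$ will do, crude estimates are enough.

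\begin{prop}\label{NK}
Let $\hat g$ be a smooth metric on $M$, let $\gamma>\hat g|_\Sigma$ be smooth, and let $\varepsilon>0$. There exist $\beta\in(0,1)$, a neighbourhood $\cU$ of $\gamma$ in the space of smooth metrics, and smooth maps $F_q[\gamma']:\Sigma\to\mathring M$, for $q\ge0$ and $\gamma'\in\cU$, with the following properties.

(i) Each $F_q[\gamma']$ depends continuously on $\gamma'$ and moves points by less than $\varepsilon$.

(ii) As $q\to\infty$, $F_q[\gamma']$ converges in $C^{1,\beta}$, uniformly in $\gamma'$, to a map $F_\infty[\gamma']$ with $F_\infty[\gamma']^*\hat g=\gamma'$.

(iii) $F_\infty[\gamma]$ is joined to the inclusion of $\Sigma$ by a path of $C^1$ embeddings that move points by less than $\varepsilon$.
\end{prop}

Embed $(M,\hat g)$ isometrically in a Euclidean space, and let $\pr$ be the nearest point projection onto $M$. In this section, $\|\cdot\|_j$ is the $C^j$ norm on $\Sigma$. Let $F_{in}$ be the inclusion, pushed into $\mathring M$ so slightly that $F_{in}^*\hat g<\gamma$. All of our maps will take values in a fixed compact neighbourhood of $F_{in}(\Sigma)$ in $\mathring M$, and all immersions will be co-oriented.

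We use two elementary facts. Firstly, given a metric $D_0$ on $\Sigma$, we can write every symmetric two-tensor $D$ as
\begin{equation}\label{DEC}
D=\sum_{j=1}^{J}\chi_j^2\,\ell_j(D)\,d\phi_j^2 .
\end{equation}
Here $\chi_j$ is a cutoff function in a chart, $\phi_j$ is a function without critical points in that chart, and $\ell_j$ is a smooth fibrewise linear functional with $\ell_j(D_0)>0$ on the support of $\chi_j$. Indeed, near each point there is a basis of tensors $d\phi^2$ in which $D_0$ has positive coefficients, and we apply a partition of unity.

Secondly, suppose that $G$ is a smooth embedding, and that a $C^1$ map $F$ satisfies
\begin{equation}\label{EMB}
|dF(v)-dG(v)|\le\tfrac14|dG(v)|\quad\text{for all }v\in T\Sigma.
\end{equation}
If $\|F-G\|_0$ is small, depending only on $G$, then $\pr((1-t)G+tF)$ is an embedding for all $t\in[0,1]$. Indeed, \eqref{EMB} gives injectivity on balls where $dG$ is almost constant, and uniform closeness to $G$ separates all other pairs of points.

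\begin{lemma}\label{STEP}
There are absolute constants $r_0,C_0>0$ with the following property. Let $\phi$ be one of the functions in \eqref{DEC}, and let $a$ be a smooth function supported in the support of the corresponding cutoff. Let $F$ be a smooth immersion, and suppose that $r=a|d\phi|_{F^*\hat g}$ satisfies $|r|\le r_0$. Suppose also that, for some $A,\Lambda\ge1$ and $k\ge2$,
\[
F^*\hat g\ge A^{-1}\gamma,\qquad \|F\|_{j+1}+\|a\|_j\le A\Lambda^j\quad(0\le j\le k).
\]
Then there is a constant $C$, depending only on $A$, $k$ and the fixed data, such that for each $\Lambda'\ge C\Lambda$ there is a smooth immersion $F'$ with
\begin{align*}
\|F'-F\|_0&\le C/\Lambda', &
|dF'(v)-dF(v)|&\le(C_0|r|+C\Lambda/\Lambda')|dF(v)|,\\
\|F'\|_{j+1}&\le C(\Lambda')^{j}\quad(j<k), &
\|F'^*\hat g-F^*\hat g-a^2d\phi^2\|_0&\le C\Lambda/\Lambda'.
\end{align*}
The map $F'$ depends continuously on $F$ and $a$.
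\end{lemma}
\begin{proof}
For small $r$, there is a smooth function $f(r)=\sqrt2\,r+O(r^3)$ such that the mean of $\cos(f(r)\sin t)$ over $t\in[0,2\pi]$ is $(1+r^2)^{-1/2}$. Then
\[
\Gamma_1+i\Gamma_2=\int_0^\theta\Big(\sqrt{1+r^2}\,e^{if(r)\sin t}-1\Big)dt
\]
is $2\pi$-periodic in $\theta$ and vanishes for $r=0$. Moreover, $|\partial_\theta\Gamma|\le C_0|r|$ and $(1+\partial_\theta\Gamma_1)^2+(\partial_\theta\Gamma_2)^2=1+r^2$. Take gradients with respect to $F^*\hat g$, and let $\nu$ be the unit normal of $F$ in $M$. Set $\xi_1=dF(\nabla\phi)/|\nabla\phi|^2$, $\xi_2=\nu/|\nabla\phi|$, and
\[
F'=\pr\Big(F+\frac1{\Lambda'}\sum_{i=1}^2\Gamma_i(r,\Lambda'\phi)\,\xi_i\Big).
\]
The $C^j$ norms of $r$ and $\xi_i$ are $O(\Lambda^j)$, which gives the bounds on $F'-F$ and $\|F'\|_{j+1}$. Since the $\xi_i$ are tangent to $M$, we have
\[
dF'=dF+(\partial_\theta\Gamma_1\,\xi_1+\partial_\theta\Gamma_2\,\xi_2)\,d\phi+O(\Lambda/\Lambda').
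\]
The first two terms induce the metric $F^*\hat g+r^2d\phi^2/|\nabla\phi|^2=F^*\hat g+a^2d\phi^2$. The remaining estimates follow.
\end{proof}

\begin{proof}[Proof of Proposition \ref{NK}]
Let $\eta>0$ be small. Decompose $D_0=(1-\eta)\gamma-F_{in}^*\hat g$ by \eqref{DEC}, and split each term into many equal parts, so that $r$ is small for each part. Apply Lemma \ref{STEP} to these parts in turn, each time with a sufficiently large $\Lambda'$. Every step satisfies \eqref{EMB}. We obtain a smooth embedding $G$, isotopic to $F_{in}$ through embeddings as close to $F_{in}$ in $C^0$ as we please, with
\[
\|G^*\hat g-(1-\eta)\gamma\|_0\le\eta^2 .
\]

From now on, we use the decomposition \eqref{DEC} associated with $D_0=\gamma$. Let $\cU$ be given by $\|\gamma'-\gamma\|_{J+2}<\eta^2$, and put $p=3J+5$. Choose $\delta_0<\eta^2$ small, depending on $G$, and set $\delta_{q+1}=\delta_q^2$. The constants $C$ below are independent of $\eta$, $G$, $\delta_0$, $q$ and $\gamma'$. We construct $F_q$ so that
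\begin{equation}\label{IND}
\|F_q^*\hat g-(1-\delta_q)\gamma'\|_0\le\delta_q^{5/4},\qquad \|F_q\|_2\le\delta_q^{-p}.
\end{equation}

The tensor $D=(1-\delta_0)\gamma'-G^*\hat g$ equals $\eta(\gamma+O(\eta))$. Therefore, the functions $a_j=\chi_j\ell_j(D)^{1/2}$ are smooth and bounded by $C\eta^{1/2}$. If $\delta_0$ is small, then $G$ and the $a_j$ satisfy the bounds of Lemma \ref{STEP} with $k=J+1$, $A=C$ and $\Lambda=\delta_0^{-1}$. Apply the lemma $J$ times, each time multiplying the frequency by $\delta_0^{-3}$ and lowering $k$ by one. The resulting map $F_0$ satisfies \eqref{IND}, with $\|F_0-G\|_0\le C\delta_0$ and $\|F_0-G\|_1\le C\eta^{1/2}$.

Given $F_q$, write $\delta=\delta_q$. Mollify $F_q$ at the scale $\rho=\delta^{p+3}$ and compose with $\pr$. This gives $\bar F$ with $\|\bar F-F_q\|_1\le C\delta^3$ and $\|\bar F\|_{j+1}\le C\rho^{-j}$ for $j\le J+1$. The tensor $D=(1-\delta^2)\gamma'-\bar F^*\hat g$ equals $\delta(\gamma'+O(\delta^{1/4}))$. Hence $a_j=\chi_j\ell_j(D)^{1/2}$ satisfies $\|a_j\|_i\le C\delta^{1/2}\Lambda^i$ for $i\le J+1$, where $\Lambda=\delta^{-p-4}$. Apply Lemma \ref{STEP} $J$ times, each time multiplying the frequency by $\delta^{-3}$. We obtain $F_{q+1}$ with
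\[
\|F_{q+1}^*\hat g-(1-\delta^2)\gamma'\|_0\le C\delta^3,\qquad \|F_{q+1}\|_2\le C\delta^{-p-4-3J}=C\delta^{1-2p}.
\]
This implies \eqref{IND} for $q+1$. In addition, $\|F_{q+1}-F_q\|_0\le C\delta$ and $\|F_{q+1}-F_q\|_1\le C\delta^{1/2}$.

The frequencies do not depend on $\gamma'$, so (i) holds. For $\beta=1/(8p)$, interpolation gives
\[
\|F_{q+1}-F_q\|_{C^{1,\beta}}\le C\delta_q^{(1-\beta)/2-2p\beta}\le C\delta_q^{1/8},
\]
which proves (ii). Finally, $\|F_\infty-G\|_1\le C\eta^{1/2}$ and $\|F_\infty-G\|_0\le C\delta_0$. Thus \eqref{EMB} holds if $\eta$ is small, and (iii) follows if $\delta_0$ is small.
\end{proof}

\section{Linear Analysis}

\subsection{Function Spaces and Gauge}
Fix $\beta\in(0,1)$, a smooth auxiliary metric with connection $\nabla$, and a collar $\Sigma\times[0,1]$. Extend the collar coordinate $z$ to a smooth function which is positive on $\mathring M$. For a tensor $f$ on $\mathring M$, set
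\[
\|f\|_{k,\delta}=\sup_{x\in\mathring M}z(x)^{-\delta}\Big(\sum_{j\le k}z(x)^j|\nabla^jf(x)|+z(x)^{k+\beta}[\nabla^kf]_{\beta,B(x)}\Big).
\]
The last term is the H\"older seminorm on the ball about $x$ whose radius is half the distance to $\Sigma$. We complete the tensors that are smooth on $M$ in the following norms:
\[
\cX:\ \sup|f|+\|\nabla f\|_{2,\beta-1},\qquad \cV:\ \|f\|_{2,\beta-1},\qquad \cY:\ \|f\|_{1,\beta-2},\qquad \cZ:\ \|f\|_{0,\beta-3}.
\]
Similarly, $c^\beta$ is the closure of the smooth sections over $\Sigma$ in $C^\beta$. The bundles will be clear from the context.

Elements of $\cX$ are $\beta$-H\"older on $M$, and they restrict to elements of $c^\beta$. The space $\cX$ is an algebra on which composition with smooth functions acts smoothly, and the other three spaces are modules over it. The operator $\nabla$ maps $\cX\to\cV\to\cY\to\cZ$, and $\cV\cdot\cV\subset\cY$ and $\cV\cdot\cY\subset\cZ$. Since the weights are negative, $C_c^\infty(\mathring M)$ is dense in $\cV$, $\cY$ and $\cZ$.

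Elements of $\cV$ have no boundary values. As a substitute, we use
\[
\cT V=\int_0^1V(\cdot,z)\,dz,
\]
computed in the product trivialisation of the collar. Splitting the integral at $z=\mathrm{dist}(x,x')$ shows that $|\cT V(x)-\cT V(x')|\le C\,\mathrm{dist}(x,x')^\beta\|V\|_\cV$. Thus $\cT:\cV\to c^\beta$ is bounded.

For $s=(g,w)$, a pair $f=(f_1,f_2)$ consisting of a symmetric tensor and a function, and a one-form $V$, define
\begin{align*}
\cE(s)&=\big(Ric(g)-\kappa\,dw\otimes dw-U(w)g,\ W(w)-\Delta w\big),\\
\cB_sf&=\dv f_1-\tfrac12d\tr f_1-\kappa f_2\,dw,\\
\cK_sV&=(\tfrac12\cL_{V^\sharp}g,\,0),\qquad P_s=\cB_s\cK_s=\tfrac12(\Delta+Ric).
\end{align*}
The Bianchi identity reads $\cB_s\cE(s)=0$. Given a background pair $b$, write $s=b+h=(g,w)$ with $h=(h_1,h_2)$. Following DeTurck \cite{De}, we set
\[
V_b(h)_k=g^{ij}\big(\nabla^b_i(h_1)_{jk}-\tfrac12\nabla^b_k(h_1)_{ij}\big),\qquad \cR_b(h)=\cE(s)-\cK_sV_b(h).
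\]
The principal part of $\cR_b$ is $(-\frac12g^{ij}\partial_i\partial_jh_1,-g^{ij}\partial_i\partial_jh_2)$. On the open set of $(b,h)\in\cX\times\cX$ where both metrics are positive definite, $V_b(h)\in\cV$, $\cR_b(h)\in\cY$ and the bounded operator $P_s:\cV\to\cZ$ depend smoothly on $(b,h)$.

Let $E$, $N$, $L$ and $\cD'$ be the derivatives at $h=0$ of $\cE(b+h)$, $V_b(h)$, $\cR_b(h)$ and $\cD(b+h)$. Dropping the subscript $b$, we have
\[
Nh=\dv h_1-\tfrac12d\tr h_1,\qquad L=E-\cK N .
\]
If $b$ solves \eqref{SYS}, then $\cB E=0$, and so
\begin{equation}\label{BL}
\cB L=-PN .
\end{equation}

\subsection{The Fredholm Property}
The symbol computation in the next proof is a variant of the one in \cite{An}. The new feature is the low regularity.

\begin{lemma}\label{FRED}
Let $b=(g,w)\in\cX$, with $g$ positive definite on $M$. Then the operators
\[
V\mapsto(PV,\cT V),\qquad h\mapsto(Lh,\ \cT Nh,\ \tr h_1|_\Sigma,\ \cD'h)
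\]
are Fredholm from $\cV$ to $\cZ\times c^\beta$ and from $\cX$ to $\cY\times c^\beta\times c^\beta\times c^\beta$, respectively.
\end{lemma}
\begin{proof}
We first treat a model. Let $g$ and $w$ be constant on $T^n\times[0,\infty)$, replace $\Delta$ with $\Delta-1$, and integrate over $[0,\infty)$ in the definition of $\cT$. For $z\ge1$, use ordinary H\"older norms weighted by $e^{-\epsilon z}$, with $\epsilon$ small.

The Dirichlet problem for $\Delta-1$ is an isomorphism $\cX\to\cY\times c^\beta$, and this remains true with one derivative fewer in the norms (cf.\ \cite{GH}). Indeed, data in $c^\beta$ extend to $\cX$ by mollification. For zero boundary data, we use the maximum principle with a barrier comparable to $\min\{z^\beta,e^{-\epsilon z}\}$, followed by interior Schauder estimates.

Let $\cI V=\int_z^\infty V\,dz'$. This operator raises weights by one and commutes with $\Delta-1$. It is inverted by $-\partial_z$, and the boundary value of $\cI V$ is $\cT V$. Consequently, $V$ solves $(\Delta-1)V=f$, $\cT V=f_0$ if and only if $\cI V$ solves the Dirichlet problem with data $(\cI f,f_0)$. This bounds $\|V\|_{1,\beta-1}$, and interior estimates bound $\|V\|_{2,\beta-1}$. So the first model operator is an isomorphism.

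For the second model operator, it suffices to restrict the three boundary components to solutions of $(\Delta-1)h=0$, parametrised by their boundary values. These solutions are sums of terms $h\,e^{i\xi\cdot x-\mu(\xi)z}$ with $h$ constant, where $\mu$ is a classical elliptic symbol of order one. We therefore obtain a square matrix of Fourier multipliers of order zero. Let $\mu_1$ be the principal part of $\mu$. The covector $\zeta=i\xi-\mu_1dz$ is null, and the principal symbol of our matrix is
\[
h\mapsto\Big(\mu_1^{-1}\big(h_1(\zeta,\cdot)-\tfrac12(\tr h_1)\zeta\big),\ \ \tr h_1,\ \ e^{2w}(h_1+2h_2g)|_{T\Sigma}\Big).
\]
Suppose that this vanishes. Identify vectors with covectors and take $|\xi|=1$, so that $\zeta=i\xi-\nu$, with $\xi$ tangential and $\nu$ a unit normal. We have $h_1|_{T\Sigma}=\varphi g|_{T\Sigma}$ with $\varphi=-2h_2$, and $h_1(\zeta,\cdot)=0$. The tangential part of the last equation gives $h_1(\nu,\cdot)|_{T\Sigma}=i\varphi\xi$, and the normal part then gives $h_1(\nu,\nu)=-\varphi$. Hence $0=\tr h_1=(n-1)\varphi$, and $h=0$. The multiplier is elliptic, so it is Fredholm on $c^\beta$.

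We now freeze coefficients on $M$. The lower order terms of $L$, $N$ and $P$ are compact. Indeed, their coefficients lie in $\cV$ or $\cY$, so they can be approximated by compactly supported ones, to which the Arzel\`a--Ascoli Theorem applies. Both operators commute with multiplication by a smooth function $\chi$ up to compact terms. For $\cT$, this holds because $V\mapsto\cT((\chi-\chi|_\Sigma)V)$ is bounded from $\cV$ to $C^1(\Sigma)$.

Let $x\in\Sigma$, and let $\chi_r$ be a cutoff function on the ball of radius $r$ about $x$ in a product chart. Then
\[
\|\chi_r\cdot(b-b(x))\|_\cX\to0\quad\text{as }r\to0 .
\]
For smooth $b$, this norm is $O(r^{1-\beta})$. The general case follows by density, because the maps $b\mapsto\chi_r\cdot(b-b(x))$ are uniformly bounded on $\cX$. Therefore, near $x$, each operator agrees up to compact terms with a small perturbation of its model, and this perturbation has a two-sided parametrix. Near interior points, Schauder theory provides one. Cover $M$ with finitely many such neighbourhoods, with parametrices $R_j$. Take a subordinate partition of unity $\chi_j$, and cutoffs $\psi_j$ with $\psi_j\chi_j=\chi_j$. Then $\sum\psi_jR_j\chi_j$ is a two-sided inverse modulo compact operators.
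\end{proof}

\subsection{Surjectivity}
Solutions of \eqref{SYS} are analytic in harmonic coordinates, by the argument of \cite{DK}. We use Malgrange's theorem \cite{Ma}: an elliptic operator with analytic coefficients, between bundles of equal rank over a connected non-compact analytic manifold, is surjective on smooth sections. The next lemma is the only place where Hypothesis \ref{H} is needed.

\begin{lemma}\label{RUNGE}
Let $s_0$ be as in Theorem \ref{T4}, and let $O\subset\mathring M$ be an open set diffeomorphic to $\mathring M$. Consider the operators associated with $s_0$ on smooth sections over $O$. Then $N(\ker L)$ is dense in $\ker P$ in the $C^\infty(O)$ topology.
\end{lemma}
\begin{proof}
Let $\cG X=(\cL_Xg_0,Xw_0)$, so that $E\cG=0$ and $N\cG=2P$. Define an invertible self-adjoint bundle map by $Af=(f_1-\frac12(\tr f_1)g_0,\,2\kappa f_2)$, with $2\kappa$ replaced by $1$ in case (E). Then $\cB=-\frac12\cG^*A$. The operator $AE$ is formally self-adjoint. In case (Q), it is minus the Hessian of
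\[
\int\big(\mathrm{scal}_g-\kappa|dw|^2-(n-1)U(w)\big)\,dV_g
\]
at a critical point. In case (E), it is the direct sum of the corresponding operator for $g$ and $-\Delta$.

We claim that every compactly supported distribution $j$ with $Ej=0$ equals $\cG Z$ for some compactly supported $Z$. Using a parametrix and Malgrange's theorem, solve $2PX=Nj$ on $O$. Then $j'=j-\cG X$ satisfies $Lj'=0$, so it is analytic. Outside a compact set $K'$, the field $-X$ is an analytic solution of
\begin{equation}\label{KILL}
\cG X'=j'.
\end{equation}
As for Killing fields \cite{No}, local solutions of \eqref{KILL} can be continued along every path. Indeed, \eqref{KILL} expresses $\nabla^2X'$ in terms of $X'$ and $\nabla j'$, so $(X',\nabla X')$ solves a linear analytic ODE along rays in any coordinate ball. This extends $X'$ analytically to the ball, and \eqref{KILL} persists by analyticity.

Under (a) of Hypothesis \ref{H}, local solutions of \eqref{KILL} are unique. Under (b), we can choose $K'$ so that $O\setminus K'$ is connected and every loop can be deformed into it. In either case, $-X$ extends from $O\setminus K'$ to a solution $X'$ on all of $O$. The field $Z=X+X'$ proves the claim.

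Now let $Y$ be a compactly supported distribution that annihilates $N(\ker L)$. Since $L$ is surjective on $C^\infty(O)$, there is a compactly supported distribution $y$ with $N^*Y=L^*y$. Equivalently,
\[
N^*(Y+\cK^*y)=E^*y .
\]
Applying $\cG^*$ gives $P^*(Y+\cK^*y)=0$. A compactly supported analytic section is zero, so $Y=-\cK^*y$ and $E^*y=0$. Since $E^*=AEA^{-1}$, the claim gives $y=A\cG Z=-2\cB^*Z$ with $Z$ compactly supported. Thus $Y=2P^*Z$, which annihilates $\ker P$. The result follows from the Hahn--Banach Theorem.
\end{proof}

Let $\Psi_\infty:M\to\mathring M$ be a $C^1$ embedding which is smooth in the interior, with $\nabla\Psi_\infty\in\cX$. Then $b_\infty=\Psi_\infty^*s_0$ lies in $\cX$ and solves \eqref{SYS} in the interior.

\begin{prop}\label{LIN}
The operators associated with $b_\infty$ have the following properties.

(i) $P:\cV\to\cZ$ has a bounded right inverse $P^+$. We write $\Pi=1-P^+P$ for the resulting projection onto $\cH=\ker P$.

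(ii) The operator $\cA h=(Lh,\ \Pi Nh,\ \tr h_1|_\Sigma,\ \cD'h)$ is Fredholm from $\cX$ to $\cY\times\cH\times c^\beta\times c^\beta$.

(iii) The operator $(L,\Pi N):\cX\to\cY\times\cH$ is surjective.
\end{prop}
\begin{proof}
Use $\Psi_\infty$ to identify $M$ with $\Omega=\Psi_\infty(M)$. The operators become those of $s_0$, and the weight $z$ is comparable to the distance to $\partial\Omega$. Tensors that are smooth near $\Omega$ restrict to elements of $\cX$.

By Lemma \ref{FRED}, the ranges of $P$ and $L$ are closed and have finite codimension. By Malgrange's theorem on $\mathring M$, they contain all smooth sections with compact support in the interior of $\Omega$. These are dense, so $P$ and $L$ are onto. A parametrix for $(P,\cT)$, corrected by an operator of finite rank, gives $P^+$. This proves (i).

The operator $(P,\cT)$ is triangular with respect to $\cV=P^+\cZ\oplus\cH$, so $\cT|_\cH$ is Fredholm. By \eqref{BL},
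\[
\cT Nh=\cT\Pi Nh-\cT P^+\cB Lh .
\]
The second operator of Lemma \ref{FRED} is therefore $\cA$ followed by a triangular Fredholm operator. This proves (ii).

By (ii), the range of $(L,\Pi N)$ is closed. Since $L$ is onto, it remains to show that $N(\ker L)$ is dense in $\cH$. Let $\varphi_t$ be the flow of a smooth compactly supported vector field on $\mathring M$ that points strictly into $\Omega$ along $\partial\Omega$. For small $t>0$, the open set $O_t=\varphi_t^{-1}(\mathring\Omega)$ contains $\Omega$. Let $P^t$ be the operator $P$ of the pair $(\varphi_t)_*s_0$ on $\Omega$. Then $P^t\to P$ in operator norm as $t\to0$. Given $V\in\cH$, set
\[
V^t=\big(1+P^+(P^t-P)\big)^{-1}V .
\]
We have $P^tV^t=0$ and $V^t\to V$ in $\cV$. Thus $\varphi_t^*V^t$ is a smooth element of $\ker P$ on $O_t$.

The maps $V\mapsto(\varphi_t^*V)|_\Omega$ are uniformly bounded on $\cV$, because the weight is negative and $\varphi_t$ moves points away from $\partial\Omega$. They converge strongly to the identity, by the density of compactly supported sections. Hence $\varphi_t^*V^t\to V$ in $\cV$. By Lemma \ref{RUNGE} on $O_t$, each $\varphi_t^*V^t$ lies in the closure of $N(\ker L)$. This proves (iii).
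\end{proof}

\section{The Dirichlet Problem}

We now prove Theorem \ref{T4}. Apply Proposition \ref{NK} with $\hat g=e^{2w_0}g_0$, and use the resulting $\beta$ in Section 4. We take the displacement in that proposition to be small enough that the wrinkling stays away from $K$ and changes $w_0$ by less than $\varepsilon/2$. We also take the collar to be disjoint from $K$.

\subsection{Background Solutions}
By (iii) of Proposition \ref{NK} and isotopy extension, $F_\infty[\gamma]$ extends to a $C^1$ embedding $\Psi:M\to\mathring M$ which is the identity near $K$. Let $\Ext$ be a linear extension operator from $\Sigma$ to $M$, supported in the collar and given in charts by mollification at the scale $z$. It preserves smoothness, its output is smooth in the interior, and it is bounded on $C^1$. Moreover, $\nabla\Ext$ maps the closure of the smooth functions in $C^{1,\beta}(\Sigma)$ boundedly into $\cX$.

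Choose a smooth map $\Psi_0$ which is $C^1$-close to $\Psi$ and is the identity near $K$. For $F$ close to $F_\infty[\gamma]$ in $C^{1,\beta}$, define
\[
\Psi_F=\pr\big(\Psi_0+\Ext(F-\Psi_0|_\Sigma)\big),\qquad b_F=\Psi_F^*s_0 .
\]
The map $\Psi_F$ extends $F$, and it is an embedding because it is $C^1$-close to $\Psi$. If $F$ is a $C^{1,\beta}$ limit of smooth maps, then $b_F\in\cX$, and $b_F$ depends continuously on $F$. Furthermore,
\[
\cE(b_F)=0,\qquad \cD(b_F)=F^*\hat g,\qquad b_F=s_0\text{ near }K .
\]
If $F$ is smooth, so is $b_F$. We apply Proposition \ref{LIN} to $\Psi_\infty=\Psi_{F_\infty[\gamma]}$.

\subsection{Correcting the Boundary Metric}
Define the smooth map
\[
\Phi(b,h)=\big(\cR_b(h)-\cR_b(0),\ \ \Pi V_b(h),\ \ \tr_bh_1|_\Sigma,\ \ \cD(b+h)-\cD(b)\big).
\]
Then $\Phi(b,0)=0$, and the derivative in $h$ at $(b_\infty,0)$ is $\cA$. Smooth sections are dense in $c^\beta$. Therefore, by (ii) and (iii) of Proposition \ref{LIN}, there is a finite-dimensional space $\cS$ of \textit{smooth} pairs $(\theta,\sigma)$ such that $\{0\}\times\{0\}\times\cS$ is a complement to the range of $\cA$. Let $\cX_0$ be a closed complement to its kernel.

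By the implicit function theorem, for $b$ near $b_\infty$ and small $e\in c^\beta$, there are unique small $h\in\cX_0$ and $(\theta,\sigma)\in\cS$ with
\begin{equation}\label{IFT}
\Phi(b,h)=(0,\,0,\,\theta,\,e+\sigma).
\end{equation}
They depend continuously on $(b,e)$, and they vanish when $e=0$. Hence
\begin{equation}\label{EST}
\|h\|_\cX+\|\sigma\|_{C^\beta}\le C\|e\|_{C^\beta},
\end{equation}
uniformly for $b$ near $b_\infty$.

\begin{lemma}\label{REG}
Suppose that $b$ is a smooth solution of \eqref{SYS} close to $b_\infty$ in $\cX$, and that $e$ is smooth and small in $c^\beta$. Then $s=b+h$ solves \eqref{SYS} and is smooth on $M$.
\end{lemma}
\begin{proof}
Let $V=V_b(h)$. Since $\cR_b(0)=0$, equation \eqref{IFT} gives $\cE(s)=\cK_sV$, and the Bianchi identity gives $P_sV=0$. Since $\Pi V=0$, we find that
\[
V=P^+PV=P^+(P-P_s)V .
\]
The operator $P-P_s$ has small norm, so $V=0$ and $\cE(s)=0$. The equation $\cR_b(h)=0$ is elliptic, so $s$ is smooth in the interior.

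For tangential regularity, we use the parameter trick (cf.\ \cite{Ang}). Let $X_1,\dots,X_l$ be smooth vector fields tangent to $\Sigma$. For $t\in\R^l$, let $\varphi_t$ be the composition of their flows for the times $t_1,\dots,t_l$. Put $b_t=\varphi_t^*b$ and $h_t=\varphi_t^*h$. The map $t\mapsto h_t\in\cX$ is continuous, because smooth sections are dense, and $t\mapsto b_t$ is smooth. Since $V=0$, naturality gives
\[
\Phi(b_t,h_t)=\big(0,\,0,\,\varphi_t^*\theta,\,\varphi_t^*(e+\sigma)\big),
\]
which is smooth in $t$.

The derivative of $\Phi(b,\cdot)$ at $h$ is close to $\cA$, so it is Fredholm. Choose a linear map $\psi:\cX\to\R^d$ which is injective on its kernel and is given by integration against sections in $C_c^\infty(\mathring M)$. Then $\psi(h_t)$ is also smooth in $t$. The map
\[
(b',h')\mapsto\big(b',\Phi(b',h'),\psi(h')\big)
\]
has injective derivative at $(b,h)$, with closed range of finite codimension. It therefore has a smooth local left inverse. It follows that $t\mapsto h_t\in\cX$ is smooth near $0$, and so $\cL_{X_1}\cdots\cL_{X_l}h\in\cX$.

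In a boundary chart $(x,z)$, all tangential derivatives $\partial_x^as$ are therefore bounded, and
\begin{equation}\label{BOOT}
|\partial_z\partial_x^as|\le C_az^{-\eta}\quad\text{for all }a,
\end{equation}
with $\eta=1-\beta<1$. The equation $\cR_b(h)=0$ has the form $g^{ij}\partial_i\partial_js=B(x,z,s,\partial s)$, where $B$ is smooth and is a quadratic polynomial in $\partial s$. Solving for $\partial_z^2s$ and using \eqref{BOOT}, we obtain $|\partial_z^2\partial_x^as|\le C'_az^{-2\eta}$.

We now integrate in $z$. If $\eta>\frac12$, then \eqref{BOOT} holds with $2\eta-1$ in place of $\eta$, so $1-\eta$ doubles. If $\eta=\frac12$, it holds with any positive exponent, and if $\eta<\frac12$, it holds with exponent $0$. After finitely many steps, every $\partial_z\partial_x^as$ is bounded. Differentiating the equation then bounds all derivatives of $s$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T4}]
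Let $\cS_1$ be the finite-dimensional space of second components of elements of $\cS$, and let $B_r$ be its closed ball of radius $r$ in the $C^\beta$ norm. For $\tau\in B_r$, set
\[
b_{q,\tau}=b_{F_q[\gamma+\tau]},\qquad e_{q,\tau}=\gamma+\tau-\cD(b_{q,\tau}).
\]
By (i) and (ii) of Proposition \ref{NK}, we can fix $r>0$ so small that, for all large $q$ and all $\tau\in B_r$, the pair $b_{q,\tau}$ is defined and is as close to $b_\infty$ as \eqref{IFT} and Lemma \ref{REG} require. Both $b_{q,\tau}$ and $e_{q,\tau}$ are smooth and depend continuously on $\tau$. Moreover, $\|e_{q,\tau}\|_{C^\beta}\to0$ uniformly in $\tau$ as $q\to\infty$.

Solve \eqref{IFT} with these data, and call the solution $h_{q,\tau}$, $\theta_{q,\tau}$, $\sigma_{q,\tau}$. By Lemma \ref{REG}, $s_{q,\tau}=b_{q,\tau}+h_{q,\tau}$ is a smooth solution of \eqref{SYS} on $M$, and
\[
\cD(s_{q,\tau})=\gamma+\tau+\sigma_{q,\tau}.
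\]
By \eqref{EST}, the continuous map $\tau\mapsto-\sigma_{q,\tau}$ sends $B_r$ into itself when $q$ is large. Brouwer's theorem gives a fixed point $\tau_q$, and then $\cD(s_{q,\tau_q})=\gamma$.

Finally, $h_{q,\tau_q}\to0$ in $\cX$ by \eqref{EST}. This gives the estimate for $w$ on $\Sigma$. Near $K$, the background equals $s_0$, so interior estimates for the equation $\cR_{s_0}(h)=0$ give convergence in $C^k(K)$.
\end{proof}

\section{Examples of Existence, Non-existence and Non-uniqueness}

\subsection{Existence}
To use Theorem \ref{T2}, we need one solution with a small boundary metric and without local symmetries.

\begin{lemma}\label{GEN}
Every closed connected manifold $Q$ of dimension $n\ge2$ has an analytic metric which has no non-zero local Killing fields, and whose scalar curvature is negative somewhere.
\end{lemma}
\begin{proof}
Start with any smooth metric and a point $x$, and write $S$ for the scalar curvature. A conformal change makes $S(x)<0$. Now add to the logarithm of the conformal factor a homogeneous polynomial of degree $2j+3$, centred at $x$ and cut off away from $x$. This changes $d(\Delta^jS)(x)$ by any desired amount, and it does not affect $S(x)$ or $d(\Delta^iS)(x)$ for $i<j$. We can thus make the differentials of $S,\Delta S,\dots,\Delta^{n-1}S$ independent at $x$. These are open conditions, so they hold for some analytic metric. The differentials are then independent on a dense set, and every local Killing field annihilates them.
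\end{proof}

\begin{lemma}\label{CK}
Consider case (Q). Let $\gamma_0$ be a constant multiple of a metric from Lemma \ref{GEN}. Let $Q'$ be either $Q$ or a closed coordinate ball in $Q$, and suppose that $\mathrm{scal}(\gamma_0)<(n-1)U(0)$ on $Q'$. Then \eqref{SYS} has a solution on $Q'\times(-\epsilon,\epsilon)$, for some $\epsilon>0$, which has no non-zero local symmetries, and which induces $\gamma_0$ and $w=0$ on $Q'\times\{0\}$.
\end{lemma}
\begin{proof}
For $g=dz^2+g_z$, the tangential part of the first equation of \eqref{SYS} and the second equation form a Cauchy--Kovalevskaya system. We solve it with the initial data
\[
g_z=\gamma_0,\qquad\partial_zg_z=0,\qquad w=0,\qquad\partial_zw=\Big(\frac{(n-1)U(0)-\mathrm{scal}(\gamma_0)}{\kappa}\Big)^{1/2}.
\]
By the Gauss and Codazzi equations, the remaining components of $\cE$ vanish at $z=0$. The Bianchi identity is a linear homogeneous Cauchy--Kovalevskaya system for them, so they vanish identically.

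A local symmetry can be continued analytically to a neighbourhood of a point of $\{z=0\}$, as in Lemma \ref{RUNGE}. It is tangent to this hypersurface, which is a regular level set of $w$. It therefore restricts to a Killing field of $\gamma_0$, which must be zero. A Killing field that vanishes on a hypersurface is zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Let $(\iota_1,\iota_2):M\to Q\times\R$ be an immersion. Scale the metric of Lemma \ref{GEN} so that $\iota_1^*\gamma_0<\gamma$ on $\Sigma$. Then choose $W(0)$ so large that $U(0)=W(0)+\lambda$ satisfies the inequality of Lemma \ref{CK} on all of $Q$. Pull back the resulting solution by $(\iota_1,t\iota_2)$. For small $t>0$, we obtain a solution $s_0$ on $M$ with $\cD(s_0)<\gamma$ and no non-zero local symmetries. Theorem \ref{T2} now gives the result.

It remains to consider the three cases, of which (i) is clear. By \cite{Ph}, a map $f$ from $M$ to a manifold $M'$ of the same dimension is homotopic to an immersion if $TM\cong f^*TM'$.

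In case (ii), $M$ has the homotopy type of a two-complex. Hence there is a map $f:M\to\R P^2\times\R$ that pulls the first Stiefel--Whitney class back to that of $M$. On any three-manifold, the second Stiefel--Whitney class is the square of the first, and these two classes determine a bundle of rank three over a two-complex. So $M$ immerses in $\R P^2\times\R$.

In case (iii), $M$ immerses in $\R^{n+1}$, and hence in an arbitrarily small ball in any $(n+1)$-manifold. Let $W$ be given. Scale the metric of Lemma \ref{GEN} so that the inequality of Lemma \ref{CK} holds on a small ball $Q'$ where the scalar curvature is negative. Immerse $M$ in a sufficiently small ball of the resulting solution, and apply Theorem \ref{T2}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C}]
Immerse $M$ in a small ball of the space form of curvature $\lambda/n$, so that the induced metric on $\Sigma$ is smaller than $\gamma$. Then apply Theorem \ref{T3}.
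\end{proof}

\subsection{Non-existence}
The next observation shows that the conformal factor in Theorem \ref{T3} and Corollary \ref{C} cannot be removed when $n=2$. It also shows that $u|_\Sigma$ cannot be prescribed in Theorem \ref{T2}. It applies, for example, to a handlebody of genus two with a hyperbolic boundary metric.

\begin{prop}
Suppose that $n=2$ and that $\gamma$ has negative Gauss curvature. Then $\gamma$ is not induced by a Ricci-flat metric on $M$. Nor is it induced by a static vacuum metric with $u$ constant on $\Sigma$.
\end{prop}
\begin{proof}
In the second case, the harmonic function $e^{-u}$ is constant. So in both cases, the metric is Ricci-flat, and hence flat. By the Gauss equation, the principal curvatures of $\Sigma$ have opposite signs at every point. The directions of positive principal curvature form a line field, so the Euler characteristic of $\Sigma$ is zero. This contradicts the Gauss--Bonnet Theorem.
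\end{proof}

\subsection{Non-uniqueness}
\begin{prop}
In Theorem \ref{T1}, every $\gamma$ is induced by infinitely many pairwise non-isometric solutions.
\end{prop}
\begin{proof}
The solution constructed in Section 5 is uniformly close to the pullback of $s_0$ by an embedding of $M$ into itself. We can therefore take its volume to be at most twice that of the initial quasi-Einstein metric. In the proof of Theorem \ref{T1}, the initial metric can be chosen with arbitrarily small volume.
\end{proof}

\end{document}
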